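\documentclass[11pt,twoside,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks

\def\rr{{\mathbb R}}
\def\rd{{\mathbb R^d}}
\def\pp{{\mathbb P}}
\def\ee{{\mathbb E}}
\def\cb{{\mathcal B}}
\def\cd{{\mathcal D}}
\def\ce{{\mathcal E}}
\def\cn{{\mathcal N}}
\def\ct{{\mathcal T}}
\def\RD{{\mathrm{RD}}}
\def\Fl{{\mathrm{Fl}}}
\def\dist{{\mathrm{dist}}}
\def\ls{\lesssim}
\def\ez{\epsilon}
\def\vz{\varphi}
\def\lz{\lambda}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Local Laws for Coulomb Gases with Doubling Equilibrium Measures and Applications to Bulk Singularities and Fekete Points
\footnotetext{{\it 2020 Mathematics Subject Classification}. Primary 60K35; Secondary 31B15, 60F10, 82B05.
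\endgraf{\it Key words and phrases.} Coulomb gas, local law, doubling measure, reverse doubling, moderate deviation, bulk singularity, Fekete point.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{13.5cm}\small
{\bf Abstract.} Let $\mu_V$ be the equilibrium measure of a Coulomb gas in $\rd$, $d\ge2$. Suppose that, on an open set, $\mu_V$ is doubling and is reverse doubling of order greater than $d-2$; the second condition is automatic in the plane. Thus the density of $\mu_V$ may vanish, blow up or fail to exist. We first bound the oscillation of the electric potential on a ball in terms of the number $n$ of particles that $\mu_V$ assigns to it, and then derive local laws which hold down to $n=1$. In the plane, at every fixed temperature, smooth linear statistics differ from their equilibrium values by $O(\log(2+n))$, and deviations of size between $\log n$ and $n$ obey the Gaussian free field rate with the exact constant. Earlier local laws at general temperature assume a density lying between two positive constants. As applications, we obtain non-trivial microscopic limits at zeros and poles of the density, local laws for singular equilibrium measures, and the equidistribution of Fekete points at their local microscopic scale.
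\end{minipage}
\end{center}

\section{Introduction}\label{s1}

The Coulomb gas with potential $V$ and inverse temperature $\beta$ is the probability measure on $(\rd)^N$ whose density is proportional to
\begin{equation}\label{1.1}
\exp\Big\{-\beta\Big[\sum_{i<j}g(x_i-x_j)+N\sum_iV(x_i)\Big]\Big\},
\end{equation}
where $g(x)\equiv-\log|x|$ if $d=2$ and $g(x)\equiv|x|^{2-d}$ if $d\ge3$. It models the one-component plasma. In the plane it includes the eigenvalues of random normal matrices ($\beta=2$), and its ground states are the weighted Fekete points; see \cite{s15}. As $N\to\infty$, the empirical measure tends to the equilibrium measure $\mu_V$. A local law says that this approximation stays accurate on balls which shrink with $N$, ideally until they hold a bounded number of particles.

Local laws at mesoscopic scales in the plane were proved by Lebl\'e \cite{l17} and by Bauerschmidt, Bourgade, Nikula and Yau \cite{bbny17}. Armstrong and Serfaty \cite{as21} reached the microscopic scale in all dimensions. With further smoothness, Gaussian fluctuations were obtained in \cite{ls18,bbny19,s23}, and the maximum of the potential was found in \cite{llz}. For ground states and low temperatures, see \cite{ao,rs,pr,ar}. In all these works the density of $\mu_V$ lies between two positive constants in the region considered, so that a single microscopic scale $N^{-1/d}$ governs the gas.

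This assumption fails already for $V(x)=|x|^4$, whose equilibrium density vanishes at the origin. The distance between neighbouring particles should then be the variable radius $\rho(x)$ determined by $N\mu_V(B(x,\rho(x)))\sim1$. This radius is familiar from the work of Christ \cite{c91} and of Marco, Massaneda and Ortega-Cerd\`a \cite{mmo} on Fock spaces with doubling weights. When $d=\beta=2$, the gas is determinantal and such bulk singularities were studied in \cite{ase,aks}. For other $\beta$, the separation estimates of Ameur \cite{a18} and the overcrowding estimates of Thoma \cite{t24} need no lower bound on the density, but by themselves they control the number of particles only from above. As far as we know, it has been open whether a local law holds at the scale $\rho(x)$ for general $\beta$, even at an isolated zero of the density.

In this paper we prove such laws for all equilibrium measures which are doubling and, if $d\ge3$, reverse doubling of order greater than $d-2$. For example, let $d=2$, let $\beta$ be fixed and let $N$ be large. If $B$ is a disc of radius $R$ in the bulk with $n\equiv N\mu_V(B)\ge1$, and $\vz\in C_c^2(B)$ satisfies $R^2\|\Delta\vz\|_\infty\le1$, then
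$$\pp\Big(\Big|\sum_i\vz(x_i)-N\int\vz\,d\mu_V\Big|>C[\log(2+n)+t]\Big)\le2e^{-t},\qquad 0\le t\le cN,$$
where $C$ depends only on $\beta$ and the doubling constant. The material is arranged in the following way.

In Section \ref{s2}, we describe the class of measures and prove a growth lemma for it (Lemma \ref{l2.2}), which plays the role of the non-degeneracy property of the obstacle problem \cite{c98}. We also introduce the quantity $\omega(B)$, the mean of the electric potential on a ball $B$ minus its infimum there.

Section \ref{s3} contains the main step. We show that, with high probability, moving one particle inside $B$ cannot lower the energy by much (Lemma \ref{l3.1}). This adapts an identity of Ameur \cite{a18} for Lagrange polynomials, and is related to the isotropic averaging of Thoma \cite{t24}. We then prove that, for such configurations, a weak bound for $\omega(B)$ implies a strong bound on a smaller ball (Proposition \ref{p3.1}). An induction on scales, as in \cite{l17,bbny17,as21}, gives Theorem \ref{t3.1}. Those papers compare the energies of whole configurations, by screening or by conditioning. We move only one particle at a time, which is why no regularity of the density is needed.

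In Section \ref{s4}, we deduce the local law (Theorem \ref{t4.1}). Since Theorem \ref{t3.1} tolerates bounded perturbations of the potential, the tilting method of Johansson \cite{j98} then gives the Laplace transform of linear statistics to leading order (Theorem \ref{t4.2}). Moderate deviations with the exact Gaussian constant, and bounds for holes and overcrowding, follow in Corollary \ref{c4.1}. What these results leave open is stated in Remark \ref{r4.1}.

In Section \ref{s5}, we specialize to bulk singularities, to singular equilibrium measures and to Fekete points.

A few words on notation. Balls are open, and $sB$ is the ball concentric with $B$ and $s$ times as large. We write $m_E(f)$ for the Lebesgue mean of $f$ over $E$, and $g(r)$ for the value of $g$ on the sphere of radius $r$. The number $c_d>0$ is defined by $-\Delta g=c_d\delta_0$. A constant is \emph{structural} if it depends only on $d$ and on the constants $C_1,\kappa,\gamma$ in \eqref{2.1} below. Unless we say otherwise, $C$ and the constants implied by $\ls$ and $\sim$ are structural.

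\section{Preliminaries}\label{s2}

\subsection{Reverse doubling measures}\label{s2.1}

\begin{defn}\label{d2.1}
Let $\Omega\subset\rd$ be open, $C_1\ge1$ and $d-2<\kappa\le\gamma$. A Borel measure $\mu$ belongs to $\RD(\Omega)$ if every ball in $\Omega$ has positive finite measure and
\begin{equation}\label{2.1}
C_1^{-1}(R/r)^\kappa\mu(B(x,r))\le\mu(B(x,R))\le C_1(R/r)^\gamma\mu(B(x,r))
\end{equation}
whenever $0<r\le R$ and $B(x,R)\subset\Omega$.
\end{defn}

\begin{rem}\label{r2.1}
(i) The second inequality is the doubling property, and it implies the first one for some $\kappa>0$. Hence, when $d=2$, every doubling measure is allowed. When $d\ge3$, these are the conditions used by Shen \cite{s99} for Schr\"odinger operators $-\Delta+\mu$.

(ii) The constants in \eqref{2.1} are unchanged by translations, dilations and multiplication of $\mu$ by a number. They are also unchanged if $\mu$ is convolved with a compactly supported probability density and $\Omega$ is shrunk accordingly. Multiplying $\mu$ by a function with values in $[1/2,3/2]$ replaces $C_1$ by $3C_1$.
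\end{rem}

For a ball $B$, let $G_B\mu$ be the Green potential of $\mu$ in $B$. Thus $-\Delta G_B\mu=c_d\mu$ in $B$, with zero boundary values.

\begin{lem}\label{l2.1}
Let $\mu\in\RD(\Omega)$ and $B\equiv B(y,r)\subset\Omega$.

{\rm(i)} $G_B\mu(y)=\int_B[g(y-z)-g(r)]\,d\mu(z)\sim r^{2-d}\mu(B)$.

{\rm(ii)} If $3B\subset\Omega$, then $\sup_BG_B\mu\ls G_B\mu(y)$.

{\rm(iii)} If $2B\subset\Omega$ and $0<s\le1/7$, then $\mu((1+s)B\setminus(1-s)B)\ls s^\theta\mu(B)$ for a structural $\theta>0$.
\end{lem}

\begin{proof}
By Fubini's theorem, the integral in (i) is a constant multiple of $\int_0^r\mu(B(y,s))s^{1-d}\,ds$. So (i) follows from \eqref{2.1} and $\kappa>d-2$.

For $x\in B$, we have $B\subset B(x,2r)\subset3B$. Hence $G_B\mu(x)\le G_{B(x,2r)}\mu(x)\ls r^{2-d}\mu(3B)$, which gives (ii).

For (iii), let $\Sigma_s\equiv\{z:\ ||z-y|-r|\le sr\}$, and let $\{z_i\}$ be a maximal $sr$-separated subset of $\partial B$. Move each $z_i$ radially outwards by $2sr$ to a point $z_i'$. The balls $B(z_i',5sr)\subset2B$ cover $\Sigma_s$, while the balls $B(z_i',sr/4)$ are disjoint and lie in $\Sigma_{3s}\setminus\Sigma_s$. Thus $\mu(\Sigma_s)\le C\mu(\Sigma_{3s}\setminus\Sigma_s)$, that is, $\mu(\Sigma_s)\le\frac C{C+1}\mu(\Sigma_{3s})$. Iteration gives (iii).
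\end{proof}

\begin{lem}\label{l2.2}
There is a structural $\ez_1>0$ with the following property. Let $\nu\in\RD(B(0,3))$ have a smooth density, and let $v\in C^2(B(0,1/4))$ satisfy
$$\Delta v\ge c_d\nu\ \text{ on }\{v>0\}\qquad\text{and}\qquad v\le\ez_1\nu(B(0,1)).$$
Then $v\le0$ on $B(0,1/8)$.
\end{lem}

\begin{proof}
Let $B\equiv B(y,r)$ have its closure in $B(0,1/4)$, and set $M\equiv\max_{\overline B}v$. We claim that, for a structural $c_0\in(0,1/2]$,
\begin{equation}\label{2.2}
0<M\le G_B\nu(y)\quad\Longrightarrow\quad v(y)\le(1-c_0)M.
\end{equation}
Indeed, let $M'\equiv\sup_BG_B\nu\ge M$ and $b\equiv M(1-G_B\nu/M')$. Then $b\ge0$ and $\Delta b\le c_d\nu$ in $B$, and $b=M\ge v$ on $\partial B$. On the open set $B\cap\{v>b\}$ we have $v>0$, so $v-b$ is subharmonic there and vanishes on its boundary. This set is therefore empty. Now \eqref{2.2} follows from $v(y)\le b(y)$ and Lemma \ref{l2.1}(ii).

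By Lemma \ref{l2.1}(i) and \eqref{2.1}, we have $G_B\nu(y)\ge c'r^\gamma\nu(B(0,1))$ for a structural $c'>0$. When $v(y)>0$, define $r(y)$ by
$$c'r(y)^\gamma\nu(B(0,1))=2v(y).$$
If the closed ball of radius $r(y)$ about $y$ lies in $B(0,1/4)$, then it contains a point $y'$ with $v(y')\ge v(y)/(1-c_0)$. Otherwise we would have $(1-c_0)M<v(y)$, hence $M<2v(y)\le G_B\nu(y)$, contrary to \eqref{2.2}.

Suppose that $v(y_0)>0$ for some $y_0\in B(0,1/8)$, and set $y_{i+1}\equiv y_i'$ as long as possible. The radii $r(y_i)$ grow at least geometrically, and each is at most $(2\ez_1/c')^{1/\gamma}$. Their partial sums are therefore at most $C\ez_1^{1/\gamma}$, which is less than $1/8$ for small $\ez_1$. So the construction never stops and $v(y_i)\to\infty$, which contradicts the upper bound for $v$.
\end{proof}

\subsection{Coulomb gases and their potentials}\label{s2.2}

For a Borel function $U:\rd\to\rr$, let
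$$H_U(x_1,\dots,x_N)\equiv\sum_{i<j}g(x_i-x_j)+\sum_iU(x_i).$$
When $e^{-\beta H_U}$ is integrable, $\pp_U$ denotes the probability measure with density proportional to it.

\begin{defn}\label{d2.2}
Let $W:\rd\to\rr$ be Borel and continuous on $\Omega$, and suppose that $\Delta W=c_d\mu$ in $\Omega$ with $\mu\in\RD(\Omega)$. For a configuration $(x_1,\dots,x_N)$, set
$$h\equiv W+\sum_ig(\cdot-x_i),\qquad h_j\equiv W+\sum_{i\ne j}g(\cdot-x_i),\qquad \Fl(\vz)\equiv\sum_i\vz(x_i)-\int\vz\,d\mu.$$
For a ball $B$ of radius $R$ with closure in $\Omega$, set
$$n_B\equiv\mu(B),\qquad\beta_B\equiv\beta R^{2-d},\qquad\omega(B)\equiv R^{d-2}\Big[m_B(h)-\inf_Bh\Big],$$
and let $\ct(B)\equiv\{\vz\in C_c^2(B):\ R^2\|\Delta\vz\|_\infty\le1\}$. Finally, set
$$k(n)\equiv\begin{cases}\log(2+n),&d=2,\\ n^{(d-2)/\kappa},&d\ge3,\end{cases}\qquad\quad
\ce(B)\equiv k(n_B)+\beta_B^{-1}\log\big(2+n_B+\beta_B^{-1}\big).$$
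\end{defn}

Notice that $k(n)=o(n)$. If $B=B(x,R)$, the change of variables $y\mapsto(y-x)/R$ turns the gas into one with potential $R^{d-2}W(x+R\,\cdot)$ and inverse temperature $\beta_B$. It preserves $n_B$, $\beta_B$, $\omega(B)$ and $\ct(B)$. We may therefore normalize any one ball to be $B(0,1)$.

\begin{lem}\label{l2.3}
Let $B\equiv B(y,r)$ have its closure in $\Omega$.

{\rm(i)} If $\vz\in\ct(B)$, then $\Fl(\vz)=-c_d^{-1}\int h\Delta\vz$ and $|\Fl(\vz)|\ls\omega(B)$.

{\rm(ii)} If $v$ is the sum of $W$ and finitely many translates of $g$, then $m_B(v)\le v(y)+Cr^{2-d}\mu(B)$.

{\rm(iii)} If $\omega(B)\le n_B$, then $\frac34B$ contains at most $Cn_B$ particles. If $\omega(B)\le n_B/C$, then $\frac12B$ contains at least one particle.
\end{lem}

\begin{proof}
Since $-\Delta h=c_d(\sum_i\delta_{x_i}-\mu)$ in $\Omega$, the identity in (i) holds. We may subtract $\inf_Bh$ from $h$ in it, which gives the inequality.

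The translates of $g$ are superharmonic, and the mean of $W$ over $\partial B(y,s)$ equals $W(y)+G_{B(y,s)}\mu(y)$. So (ii) follows from Lemma \ref{l2.1}(i).

For (iii), apply (i) to fixed multiples of two cutoff functions. The first equals $1$ on $\frac34B$ and is supported in $B$. The second equals $1$ on $\frac14B$ and is supported in $\frac12B$; recall that $\mu(\frac14B)\sim n_B$.
\end{proof}

The equilibrium measure $\mu_V$ minimizes $\iint g(x-y)\,d\nu(x)\,d\nu(y)+2\int V\,d\nu$ among probability measures $\nu$. In Sections \ref{s4} and \ref{s5} we make the following assumption.

\medskip
\noindent{\bf(H)} $V$ is continuous, $V(x)/\log|x|\to\infty$ as $|x|\to\infty$, and $\mu_V\in\RD(\Omega)$ for some nonempty bounded open set $\Omega$.
\medskip

Then $\mu_V$ is unique and has compact support, which contains $\Omega$. By Frostman's theorem \cite[Chapter 2]{s15}, $g*\mu_V+V$ is constant almost everywhere in $\Omega$. So Definition \ref{d2.2} applies with
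$$W\equiv NV\qquad\text{and}\qquad\mu\equiv N\mu_V,$$
and $\pp\equiv\pp_W$ is the gas \eqref{1.1}. Let $L_N\equiv N^{-1}\sum_i\delta_{x_i}$, and let $d_{BL}$ be the bounded Lipschitz distance. The only global fact that we need is the following one.

\begin{thm}\label{t2.1}
Assume {\rm(H)} and let $\eta>0$. There are $C_\eta,c_\eta>0$, depending on $V$ and $\eta$, such that, for $N\ge C_\eta$ and $\beta N\ge C_\eta\log N$,
$$\pp\big(d_{BL}(L_N,\mu_V)>\eta\big)\le e^{-c_\eta\beta N^2}.$$
Moreover, $d_{BL}(L_N,\mu_V)\le\eta$ for every minimizer of $H_W$ with $N\ge C_\eta$.
\end{thm}

The first assertion is a consequence of the large deviation principle for $L_N$ in \cite[Theorem 1.1]{cgz}. This holds at speed $\beta N^2$ along every sequence with $\beta N/\log N\to\infty$, and its rate function is good and vanishes only at $\mu_V$. For the second assertion, see \cite[Chapter 2]{s15}.

\section{Oscillation estimates for the potential}\label{s3}

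In this section, $W$, $\mu$ and $\Omega$ are as in Definition \ref{d2.2}, and {\rm(H)} is not assumed.

For $n\ge1/2$, let $\sigma(n)\equiv c_1n^{-1/\kappa}$. By \eqref{2.1}, we can fix a structural $c_1>0$ so small that $\sigma(n)\le1/100$, that $2C_1c_1^\kappa\le1$, and that the following holds. If $B=B(0,1)$, $4B\subset\Omega$, $n\equiv n_B\ge1/2$ and $\sigma\equiv\sigma(n)$, then $\mu(B(y,\sigma))\le1$ for all $y\in B$.

The mean of $g$ over any ball of radius $\sigma$ is at most $g(\sigma)+C\sigma^{2-d}\ls k(n)$. Together with Lemma \ref{l2.3}(ii), this shows that, for all $y\in B$ and all $j$,
\begin{equation}\label{3.1}
m_{B(y,\sigma)}(h_j)\le h_j(y)+Ck(n)\qquad\text{and}\qquad m_{B(y,\sigma)}(h)\le h_j(y)+Ck(n).
\end{equation}

\begin{defn}\label{d3.1}
Let $T\ge0$ and let $B$ have radius $R$. A configuration is \emph{$T$-stable in $B$} if $h_j(x_j)\le h_j(y)+TR^{2-d}$ for all $y\in\frac12B$ and all $j$ with $x_j\in\frac12B$.
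\end{defn}

\begin{prop}\label{p3.1}
There is a structural $\ez_2\in(0,1)$ with the following property. Let $4B\subset\Omega$ and $n\equiv n_B\ge1/2$. Suppose that a configuration is $T$-stable in $B$ and that
$$\omega(B)\le\ez_2n\qquad\text{and}\qquad T+k(n)\le\ez_2n.$$
Then $\omega(rB)\ls r^{d-2}[T+k(n)]$ for all $r\in[\sigma(n),1/10]$.
\end{prop}

\begin{proof}
Normalize $B=B(0,1)$, and write $\sigma\equiv\sigma(n)$ and $S\equiv T+k(n)$. By Lemma \ref{l2.3}(iii), $\frac12B$ contains a particle. Let
$$e\equiv\max\Big\{h_j(x_j):\ x_j\in\tfrac12B\Big\}\qquad\text{and}\qquad u\equiv h-e+T.$$
By stability, $e$ is finite. Let $j$ attain the maximum. For $y\in\frac12B$ we have $g(y-x_j)\ge0$, and hence $h(y)\ge h_j(y)\ge e-T$. Thus
\begin{equation}\label{3.2}
u\ge0\quad\text{on }\tfrac12B.
\end{equation}
On the other hand, \eqref{3.1} gives
\begin{equation}\label{3.3}
m_{B(x_i,\sigma)}(u)\le T+Ck(n)\quad\text{for every particle }x_i\in\tfrac12B.
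\end{equation}
In particular, $\inf_Bh\le e+Ck(n)$. Therefore $u\le h-\inf_Bh+CS$, and
\begin{equation}\label{3.4}
\int_{\frac12B}u\ls\omega(B)+S\le2\ez_2n.
\end{equation}

Let $\phi\ls\sigma^{-d}$ be a smooth radial probability density supported in $B(0,\sigma/2)$. If $y\in\frac25B$ is within distance $\sigma/2$ of a particle $x_i$, then $B(y,\sigma/2)\subset B(x_i,\sigma)\subset\frac12B$. By \eqref{3.2} and \eqref{3.3}, we then have $u*\phi(y)\le C_2S$ for a structural $C_2$. Set
$$v\equiv u*\phi-C_2S\qquad\text{and}\qquad\nu\equiv\mu*\phi.$$
No particle lies within distance $\sigma/2$ of a point of $\frac25B\cap\{v>0\}$. So $\Delta v=c_d\nu$ on this set, and $v_+$ is subharmonic in $\frac25B$. By \eqref{3.2} and \eqref{3.4},
$$\sup_{\frac14B}v_+\ls\int_{\frac25B}v_+\le\int_{\frac25B}u*\phi\le\int_{\frac12B}u\ls\ez_2n.$$
By Remark \ref{r2.1}(ii), $\nu\in\RD(3B)$, and $\nu(B)\ge\mu(\frac12B)\sim n$. If $\ez_2$ is small, Lemma \ref{l2.2} applies and yields $u*\phi\le C_2S$ on $\frac18B$.

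Finally, let $\sigma\le r\le1/10$. Then $r+\sigma/2<1/8$, and \eqref{3.2} gives
$$\int_{rB}u\le\int_{(r+\sigma/2)B}u*\phi\ls r^dS.$$
Since $\inf_{rB}u\ge0$, we conclude that $\omega(rB)\le r^{d-2}m_{rB}(u)\ls r^{d-2}S$.
\end{proof}

We next show that typical configurations are stable. We allow a bounded perturbation $w$ of the potential; the functions $h$ and $h_j$ are still defined by means of $W$ alone.

\begin{lem}\label{l3.1}
Let $B$ have radius $R$, with $4B\subset\Omega$ and $n\equiv n_B\ge1/2$. Let $w$ be a Borel function with $|w|\le AR^{2-d}$ on $B$, and let $t\ge0$. Outside an event of $\pp_{W+w}$-probability at most $e^{-t}$, every configuration with $\omega(B)\le n$ is $T$-stable in $B$, where
$$T\equiv C\big\{k(n)+A+\beta_B^{-1}[\log(2+n)+t]\big\}.$$
\end{lem}

\begin{proof}
Normalize $B=B(0,1)$. Let $E\equiv\frac34B$ and $f_j\equiv h_j+w$. Let $\cn$ be the number of particles in $E$, and $\cn_j$ the number of those other than $x_j$. Define
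$$Y_j\equiv\frac{\chi_E(x_j)}{1+\cn_j}\,e^{\beta f_j(x_j)}\,m_E\big(e^{-\beta f_j}\big).$$
Given the other particles, $x_j$ has density $Z_j^{-1}e^{-\beta f_j}$ for a normalizing constant $Z_j$. The conditional expectation of $Y_j$ is therefore
$$\frac1{(1+\cn_j)Z_j}\int_Ee^{-\beta f_j},$$
which is also the conditional expectation of $\chi_E(x_j)/(1+\cn_j)$. Since $1+\cn_j=\cn$ when $x_j\in E$, summing over $j$ shows that $\sum_jY_j$ has expectation at most $1$. So $\sum_jY_j\le e^t$ outside an event of probability at most $e^{-t}$.

Suppose that this bound holds and that $\omega(B)\le n$. Then $\cn\ls n$ by Lemma \ref{l2.3}(iii). Let $x_j,y\in\frac12B$ and $\sigma\equiv\sigma(n)$. As $B(y,\sigma)\subset E$, Jensen's inequality gives
$$\exp\big\{\beta[f_j(x_j)-m_{B(y,\sigma)}(f_j)]\big\}\le\sigma^{-d}\cn Y_j\ls n^{1+d/\kappa}e^t.$$
Taking logarithms and using $|w|\le A$ and \eqref{3.1}, we obtain $h_j(x_j)\le h_j(y)+T$.
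\end{proof}

\begin{thm}\label{t3.1}
There is a structural $\ez_0>0$ with the following property. Let $B$ have radius $R$ and $n_B\ge1/2$. Let $L\ge1$ be an integer, $B^*\equiv10^LB$ and $n^*\equiv\mu(B^*)$, and assume that $4B^*\subset\Omega$. Let $|w|\le AR^{2-d}$ on $B^*$ and let $t\ge0$. If
\begin{equation}\label{3.5}
k(n^*)+10^{L(d-2)}\big\{A+\beta_B^{-1}[\log(2+n^*)+t+L]\big\}\le\ez_0n^*,
\end{equation}
then
$$\pp_{W+w}\Big(\omega(B^*)\le\ez_0n^*\ \text{ and }\ \omega(B)>C[\ce(B)+A+t/\beta_B]\Big)\le e^{-t}.$$
\end{thm}

\begin{proof}
For $0\le l\le L$, let $B_l\equiv10^lB$, $n_l\equiv\mu(B_l)$ and
$$S_l\equiv k(n_l)+10^{l(d-2)}\big\{A+\beta_B^{-1}[\log(2+n_l)+t+l]\big\}.$$
Apply Lemma \ref{l3.1} to $B_l$, with $t+l$ in place of $t$, for each $l=1,\dots,L$. After discarding an event of probability at most $\sum_{l\ge1}e^{-t-l}\le e^{-t}$, we may assume that the configuration is $CS_l$-stable in $B_l$ whenever $1\le l\le L$ and $\omega(B_l)\le n_l$. We also assume that $\omega(B_L)\le\ez_0n_L$.

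Call $l\ge1$ \emph{good} if $S_l\le\ez_0n_l$. By \eqref{3.5}, $L$ is good. By \eqref{2.1}, $n_l\ls n_{l-1}$ and $n_l\ge10^{l\kappa}/(2C_1)$, so that $\sigma(n_l)\le10^{-l}$. Let $\ez_0\le\ez_2$ be small enough. If $l$ is good and $\omega(B_l)\le\ez_2n_l$, then Proposition \ref{p3.1}, with $r=1/10$ and with $r=10^{-l}$, gives
\begin{equation}\label{3.6}
\omega(B_{l-1})\le CS_l\le\ez_2n_{l-1}\qquad\text{and}\qquad\omega(B)\ls10^{-l(d-2)}S_l.
\end{equation}
Let $l\ge1$ be the least index such that $l,l+1,\dots,L$ are all good. By downward induction, \eqref{3.6} holds for this $l$. If $l=1$, we are done, because $S_1\ls\ce(B)+A+t/\beta_B$.

Suppose that $l>1$, and set $i\equiv l-1$ and $q\equiv10^{-i(d-2)}n_i$. Since $l$ is good, \eqref{3.6} gives $\omega(B)\ls q$. Since $i$ is not good, we have $S_i>\ez_0n_i$, and there are two cases.

If $k(n_i)\ge\ez_0n_i/2$, then $q\le n_i\ls1\ls\ce(B)$.

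Otherwise,
$$q\ls A+\beta_B^{-1}[\log(2+n_i)+t+i].$$
By \eqref{2.1}, $q\ge10^{i(\kappa-d+2)}/(2C_1)$. Hence $i\ls\log(2+q)$, and consequently $\log(2+n_i)\ls\log(2+q)$. Thus $q\le a+b\log(2+q)$, where $a\equiv C(A+t/\beta_B)$ and $b\equiv C/\beta_B$. By the concavity of the logarithm, $b\log(2+q)\le b\log(2+2b)+1+q/2$. It follows that
$$q\le2a+2+2b\log(2+2b)\ls\ce(B)+A+t/\beta_B.$$
In both cases $\omega(B)$ satisfies the required bound.
\end{proof}

\begin{rem}\label{r3.1}
A minimizer of $H_W$ is $0$-stable in every ball. The proof above therefore applies to it, with $A=t=\beta^{-1}=0$ and no exceptional event. That is, if $k(n^*)\le\ez_0n^*$ and $\omega(B^*)\le\ez_0n^*$, then $\omega(B)\ls k(n_B)$.
\end{rem}

\section{Local laws and Gaussian deviations}\label{s4}

From now on we assume {\rm(H)}. Fix a compact set $K\subset\Omega$ and let $r_0\equiv\dist(K,\partial\Omega)/4$. Let $\cb_N$ be the family of balls $B$ with centre in $K$, radius at most $r_0/10$ and $n_B=N\mu_V(B)\ge1$. The positive constants $C_*$ and $c_*$ may depend on $V$, $\Omega$ and $K$, and we suppose that
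\begin{equation}\label{4.1}
N\ge C_*\qquad\text{and}\qquad\beta N\ge C_*\log N.
\end{equation}
Apart from this, $\beta$ may depend on $N$ in any way.

\begin{thm}\label{t4.1}
There are $C_*$ and $c_*$ such that, under \eqref{4.1}, for all $B\in\cb_N$ and $0\le t\le c_*\beta N$,
$$\pp\big(\omega(B)>C[\ce(B)+t/\beta_B]\big)\le2e^{-t}.$$
The same estimate holds with $\sup_{\vz\in\ct(B)}|\Fl(\vz)|$ in place of $\omega(B)$.
\end{thm}

For a ball $B$ of radius $R$ and $\vz\in\ct(B)$, let $\cd(\vz)\equiv c_d^{-1}R^{2-d}\int|\nabla\vz|^2$. By the maximum principle and an integration by parts, $\|\vz\|_\infty+\cd(\vz)\ls1$.

\begin{thm}\label{t4.2}
There are $C_*$ and $c_*$ such that, under \eqref{4.1}, for all $B\in\cb_N$, $\vz\in\ct(B)$ and real $\lz$ with $|\lz|\le c_*n_B$,
$$\Big|\log\ee\,e^{-\beta_B\lz\,\Fl(\vz)}-\frac{\beta_B\lz^2}2\,\cd(\vz)\Big|\le C\beta_B|\lz|\Big[\ce(B)+|\lz|\Big(\frac{|\lz|}{n_B}\Big)^{1/\gamma}\Big].$$
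\end{thm}

\begin{rem}\label{r4.1}
(i) These estimates show equidistribution once $n_B$ is a large multiple of $\ce(B)$. If $d=2$ and $\beta$ is bounded below, then $\ce(B)$ is of order $\log(2+n_B)$, and it suffices that $n_B$ exceed a constant. No smaller scale is possible. In general, it suffices that $n_B\ge C$ and $\beta R^{2-d}n_B\ge C\log(2+n_B)$. Up to the logarithm, the second condition says that $R$ exceeds the local Debye length.

(ii) For the Ginibre ensemble, $\omega(B)$ has order $\log N$ on a fixed disc in the bulk \cite{l20}. So the logarithm in the bound for $\omega(B)$ cannot be removed.

(iii) We do not treat the edge of the support of $\mu_V$, and we prove no central limit theorem. For smooth positive densities, the results of \cite{ls18,bbny19,s23} on linear statistics are more precise than ours, and \cite{as21} also gives exponential moments of the local energy. We do not know whether the logarithm is needed for a single linear statistic under {\rm(H)}.
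\end{rem}

For $B\in\cb_N$, let $L\ge1$ be the integer for which $B^*\equiv10^LB$ has radius in $(r_0/10,r_0]$. Then $4B^*\subset\Omega$. By the compactness of $K$ and by \eqref{2.1},
\begin{equation}\label{4.2}
c_2N\le n^*\le N,\qquad L\ls\log(2+N),\qquad10^{L(d-2)}n_B\le C_1n^*,
\end{equation}
where $c_2>0$ depends on $V$, $\Omega$ and $K$. The first lemma starts the induction on scales.

\begin{lem}\label{l4.1}
For each $\ez>0$ there is $\eta>0$, depending on $\ez$, $V$, $\Omega$ and $K$, such that $d_{BL}(L_N,\mu_V)\le\eta$ implies $\omega(B^*)\le\ez n^*$ for all $B\in\cb_N$.
\end{lem}

\begin{proof}
Let $y\in B^*$ and $0<s\le r_0$. By Lemma \ref{l2.3}(ii) and \eqref{2.1},
$$m_{B(y,s)}(h)-h(y)\ls Nr_0^{-\kappa}s^{\kappa-d+2}.$$
Almost everywhere in $\Omega$, $h$ differs from $Ng*(L_N-\mu_V)$ by a constant. Hence
$$m_{B^*}(h)-m_{B(y,s)}(h)=N\int\Phi\,d(L_N-\mu_V),$$
where $\Phi(z)\equiv m_{B^*}(g(\cdot-z))-m_{B(y,s)}(g(\cdot-z))$. This function is bounded and Lipschitz on $\rd$, with bounds depending only on $d$, $s$ and $r_0$. Add the two estimates, choose first $s$ and then $\eta$ small, and use \eqref{4.2}.
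\end{proof}

\begin{proof}[Proof of Theorem \ref{t4.1}]
We apply Theorem \ref{t3.1} with $w=0$ and $A=0$. Since $10^{L(d-2)}\beta_B^{-1}\le r_0^{d-2}/\beta$, it follows from \eqref{4.2} that the left side of \eqref{3.5} is at most
$$k(N)+Cr_0^{d-2}\beta^{-1}[\log(2+N)+t].$$
This is at most $\ez_0n^*$ if $c_*$ is small and $C_*$ is large. By Lemma \ref{l4.1} and Theorem \ref{t2.1},
$$\pp\big(\omega(B^*)>\ez_0n^*\big)\le e^{-c_\eta\beta N^2}\le e^{-t},$$
provided that $c_*\le c_\eta$ and $C_*\ge C_\eta$. This proves the first assertion. The second follows from Lemma \ref{l2.3}(i).
\end{proof}

Tilting the gas by $\vz$ adds a multiple of $\Delta\vz\,dx$ to $\mu$, and the result need not be a positive measure. The next lemma corrects this at the price of a bounded error in the potential.

\begin{lem}\label{l4.2}
Let $B$ have radius $R$, with $4B\subset\Omega$. Let $\vz\in\ct(B)$ and $0<r\le1/2$. There are a Borel function $f$ supported in $2B$ and a continuous function $\psi$ on $\rd$ such that, for a structural $C_3$,
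$$\Delta(R^{2-d}\psi)=c_df\mu,\qquad\|f\|_\infty\le C_3r^{-\gamma}/n_B,\qquad\|\vz-\psi\|_\infty\ls r.$$
\end{lem}

\begin{proof}
Normalize $B=B(0,1)$. Partition $\rd$ into congruent cubes of diameter $r$, and keep the cubes $Q$ that meet $B$. Define
$$f\equiv\sum_Q\frac{\int_Q\Delta\vz}{c_d\,\mu(Q)}\,\chi_Q\qquad\text{and}\qquad\psi\equiv-g*(f\mu).$$
By \eqref{2.1}, $r^\gamma n_B\ls\mu(Q)$, which gives the bound for $f$. By Lemma \ref{l2.1}(i) and \eqref{2.1}, the contribution of $B(y,s)$ to $\psi(y)$ tends to $0$ with $s$, uniformly in $y$. So $\psi$ is continuous.

Since $\vz=-c_d^{-1}g*\Delta\vz$, we have $\vz-\psi=\sum_Qg*\tau_Q$, where
$$\tau_Q\equiv\chi_Q\,\big(f\mu-c_d^{-1}\Delta\vz\,dx\big).$$
Each $\tau_Q$ has integral zero and total variation at most $Cr^d$. Fix $y\in\rd$. If $\dist(y,Q)\ge r$, then $|g*\tau_Q(y)|\ls r^{d+1}\dist(y,Q)^{1-d}$. The sum of these terms is at most $Cr\int_{2B}|y-z|^{1-d}\,dz\ls r$.

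There are at most $C$ other cubes. Each lies in $B(y,2r)$ and satisfies $\mu(B(y,2r))\ls\mu(Q)$. For such a cube, Lemma \ref{l2.1}(i), applied to $\mu$ and to Lebesgue measure, gives
$$|g*\tau_Q(y)|\le\int[g(y-z)-g(2r)]\,d|\tau_Q|(z)\ls r^2.$$
Adding the two contributions proves the last estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t4.2}]
Write $n\equiv n_B$, and let $R$ be the radius of $B$. For $0<|\lz|\le c_*n$, let $\pp^\lz$ be the gas with potential $W+\lz R^{2-d}\vz$, and let $\ee^\lz$ be its expectation. The function $F(\lz)\equiv\log\ee\,e^{-\beta_B\lz\,\Fl(\vz)}$ satisfies
$$F(0)=0\qquad\text{and}\qquad F'(\lz)=-\beta_B\,\ee^\lz\Fl(\vz).$$
It therefore suffices to prove that
\begin{equation}\label{4.3}
\ee^\lz|\Fl(\vz)+\lz\cd(\vz)|\ls\ce(B)+|\lz|r,\qquad\text{where }r\equiv(2C_3|\lz|/n)^{1/\gamma}.
\end{equation}

If $c_*$ is small, then $r\le1/2$. Let $f$ and $\psi$ be given by Lemma \ref{l4.2}, so that $|\lz f|\le1/2$. Set
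$$W'\equiv W+\lz R^{2-d}\psi,\qquad\mu'\equiv(1+\lz f)\mu,\qquad w\equiv\lz R^{2-d}(\vz-\psi).$$
Then $\pp^\lz=\pp_{W'+w}$, and $|w|\le AR^{2-d}$ with $A\equiv C|\lz|r$. Moreover, $\Delta W'=c_d\mu'$ in $\Omega$, and $\mu'\in\RD(\Omega)$ with the constant $3C_1$. Let $h'$, $\omega'$ and $\ez_0'$ correspond to $W'$. By Lemma \ref{l2.3}(i),
$$\Fl(\vz)=-c_d^{-1}\int h'\Delta\vz+c_d^{-1}\lz R^{2-d}\int\psi\Delta\vz.$$
Replacing $\psi$ by $\vz$ in the last integral, we obtain
\begin{equation}\label{4.4}
|\Fl(\vz)+\lz\cd(\vz)|\ls\omega'(B)+A.
\end{equation}

We now check the hypotheses of Theorem \ref{t3.1} for $W'$ and $0\le t\le c_*\beta N$. Notice that $\mu'$ and $\mu$ are comparable, and that $\mu'(B)\ge1/2$. By \eqref{4.2}, $10^{L(d-2)}|\lz|\le C_1c_*n^*$. Hence $10^{L(d-2)}A\ls c_*n^*$, and \eqref{3.5} holds for $\mu'$ as in the proof of Theorem \ref{t4.1}. Since $\|\psi\|_\infty\ls1$, the same bound for $\lz$ gives
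$$\omega'(B^*)\le\omega(B^*)+Cc_*n^*$$
and
$$\frac{d\pp^\lz}{d\pp}\le e^{2\beta_B|\lz|N\|\vz\|_\infty}\le e^{Cr_0^{2-d}c_*\beta N^2}.$$
Take $\eta$ from Lemma \ref{l4.1} with $\ez=\ez_0'/4$. Then take $c_*$ small and $C_*$ large. By Theorem \ref{t2.1},
$$\pp^\lz\big(\omega'(B^*)>\ez_0'\mu'(B^*)\big)\le e^{-c_\eta\beta N^2/2}\le e^{-t}.$$
Theorem \ref{t3.1} and \eqref{4.4} now show that
$$\pp^\lz\big(|\Fl(\vz)+\lz\cd(\vz)|>C[\ce(B)+A+t/\beta_B]\big)\le2e^{-t},\qquad0\le t\le c_*\beta N.$$
We also have the trivial bound $|\Fl(\vz)+\lz\cd(\vz)|\ls N$. Integrating the tail gives
$$\ee^\lz|\Fl(\vz)+\lz\cd(\vz)|\ls\ce(B)+A+\beta_B^{-1}+Ne^{-c_*\beta N}.$$
The last term is at most $1$ if $C_*\ge1/c_*$, and $1+\beta_B^{-1}\ls\ce(B)$. This proves \eqref{4.3}.
\end{proof}

\begin{cor}\label{c4.1}
Assume \eqref{4.1}, and let $B\in\cb_N$ and $\vz\in\ct(B)$.

{\rm(i)} If $C\ce(B)\le\tau\le c_*n_B$, then $\pp(|\Fl(\vz)|\ge\tau)\le2e^{-\beta_B\tau^2/C}$.

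{\rm(ii)} Let $N$, $\beta$, $B$, $\vz$ and $\tau>0$ vary along a sequence such that $\ce(B)/\tau\to0$, $\tau/n_B\to0$ and $\liminf\cd(\vz)>0$. Then
$$\log\pp(\Fl(\vz)>\tau)=-(1+o(1))\,\frac{c_d\,\beta\,\tau^2}{2\int|\nabla\vz|^2}.$$

{\rm(iii)} For each $\ez\in(0,1)$ there is $C_\ez$, depending also on $V$, $\Omega$ and $K$, such that the following holds. If $2B\in\cb_N$ and $n_B\ge C_\ez\ce(B)$, then
$$\pp\big(|\#\{i:\ x_i\in B\}-n_B|\ge\ez n_B\big)\le4e^{-\beta_Bn_B^2/C_\ez}.$$
\end{cor}

\begin{proof}
Theorem \ref{t4.2} gives $F(\lz)\le C'\beta_B[\lz^2+|\lz|\ce(B)]$ with a structural $C'\ge1$. If $\tau\ge2C'\ce(B)$, then Markov's inequality with $\lz=\pm\tau/(4C')$ proves (i).

For (ii), let $a\equiv\beta_B\tau^2/\cd(\vz)$. Since $\beta_B\ce(B)^2$ is bounded below and $\cd(\vz)\ls1$, we have $a\to\infty$. For each real $s$, Theorem \ref{t4.2} with $\lz=-s\tau/\cd(\vz)$ gives
$$a^{-1}\log\ee\,e^{as\,\Fl(\vz)/\tau}\to s^2/2.$$
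So (ii) follows from the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{dz}.

For (iii), use Lemma \ref{l2.1}(iii) to choose $s$, depending on $\ez$, with $\mu((1+s)B\setminus(1-s)B)\le\ez n_B/2$. Take smooth functions $\vz_\pm$ such that
$$\chi_{(1-s)B}\le\vz_-\le\chi_B\le\vz_+\le\chi_{(1+s)B}\qquad\text{and}\qquad s^2\vz_\pm/C\in\ct(2B).$$
On the event in (iii), one of $|\Fl(\vz_\pm)|$ is at least $\ez n_B/2$. Since $\ce(2B)\ls\ce(B)$, it remains to apply (i) on $2B$ with $\tau=\min\{c_*,s^2\ez/(2C)\}\,n_B$.
\end{proof}

\section{Some applications}\label{s5}

We now describe three settings covered by Section \ref{s4}.

\subsection{Bulk singularities}\label{s5.1}

Suppose that the density of $\mu_V$ in $\Omega$ is comparable to $|P|^a$, where $P\ne0$ is a polynomial and $a>0$. Then $\mu_V(B)$ is comparable to $|B|\sup_B|P|^a$, so \eqref{2.1} holds with $\kappa=d$ and $\gamma=d+a\deg P$. Thus the density may vanish to finite order along an algebraic set.

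Suppose next that the density is comparable to $|x|^a$ with $a>-2$, as it is for $V(x)=|x|^{a+2}$. Then $\mu_V(B(x,r))$ is comparable to $r^d(r+|x|)^a$, and \eqref{2.1} holds with $\kappa=d+\min\{a,0\}$ and $\gamma=d+\max\{a,0\}$.

\begin{thm}\label{t5.1}
Assume {\rm(H)} with $0\in\Omega$, and suppose that the density of $\mu_V$ in $\Omega$ is comparable to $|x|^a$ for some $a>-2$. Let $\ell_N\equiv N^{-1/(d+a)}$, and suppose that $\beta\ge\beta_0\ell_N^{d-2}$ for a fixed $\beta_0>0$. Set
$$\Xi_N\equiv\sum_i\delta_{x_i/\ell_N}\qquad\text{and}\qquad n_r\equiv N\mu_V(B(0,r\ell_N)).$$
For each $\ez\in(0,1)$ there are $c,r_1>0$ such that, for all $r\ge r_1$,
$$\limsup_{N\to\infty}\pp\big(|\Xi_N(B(0,r))-n_r|\ge\ez n_r\big)\le4\exp\{-c\,r^{d+2a+2}\}.$$
The point processes $\Xi_N$ are tight in the vague topology, and every subsequential limit has infinitely many points almost surely.
\end{thm}

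\begin{proof}
Since $\beta N\ge\beta_0N^{(a+2)/(d+a)}$, condition \eqref{4.1} holds for large $N$. For $B\equiv B(0,r\ell_N)$, the number $n_B=n_r$ is comparable to $r^{d+a}$, and $\beta_B\ge\beta_0r^{2-d}$. As $a>-2$, the ratio $\ce(B)/n_B$ tends to $0$ as $r\to\infty$, uniformly for large $N$. The estimate is then Corollary \ref{c4.1}(iii) with $K=\{0\}$.

Take $\ez=1/2$. The upper bound for $\Xi_N(B(0,r))$ gives tightness. The lower bound passes to any limit on closed balls, by the portmanteau theorem. Letting $r\to\infty$ proves the last assertion.
\end{proof}

When $d=2$ and $a=0$, the exponent $r^4$ is the one predicted by Jancovici, Lebowitz and Manificat \cite{jlm}.

\subsection{Singular equilibrium measures in the plane}\label{s5.2}

Let $\mu_0$ be any doubling measure on $\rr^2$, normalized so that the unit disc $\Omega$ has measure $1$. Such a measure may be singular with respect to Lebesgue measure; take, for instance, the product of two of the doubling measures on the line constructed in \cite{t89}. Define
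$$V(x)\equiv-g*(\chi_\Omega\mu_0)(x)+\dist(x,\Omega)^2.$$
This function is continuous by Lemma \ref{l2.1}(i). Moreover, $g*(\chi_\Omega\mu_0)+V$ is nonnegative and vanishes on $\overline\Omega$. By Frostman's characterization, $\mu_V=\chi_\Omega\mu_0$, and so {\rm(H)} holds.

Fix $\beta>0$. On every disc $B\in\cb_N$, Theorem \ref{t4.1} shows that smooth linear statistics are within $O(\log(2+n_B))$ of their equilibrium values. By Corollary \ref{c4.1}(ii), for $\log(2+n_B)\ll\tau\ll n_B$ and $\cd(\vz)$ bounded below,
$$\log\pp(\Fl(\vz)>\tau)=-(1+o(1))\,\frac{\pi\beta\tau^2}{\int|\nabla\vz|^2}.$$
This is the same rate as for a uniform background, although $\mu_V$ may have no density.

\subsection{Fekete points}\label{s5.3}

For $x\in K$, let $\rho(x)\equiv\sup\{r>0:\ N\mu_V(B(x,r))\le1\}$. By \eqref{2.1}, $\rho\to0$ uniformly on $K$ as $N\to\infty$.

\begin{thm}\label{t5.2}
Assume {\rm(H)}. There is $C_*$ such that, for $N\ge C_*$, every minimizer of $H_{NV}$ has the following properties.

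{\rm(i)} $|\Fl(\vz)|\ls k(n_B)$ for all $B\in\cb_N$ and $\vz\in\ct(B)$.

{\rm(ii)} For every $x\in K$, the ball $B(x,C\rho(x))$ contains a particle.

{\rm(iii)} If $x_j\in K$ and $i\ne j$, then $|x_i-x_j|\ge\rho(x_j)/C$.
\end{thm}

\begin{proof}
By Theorem \ref{t2.1}, Lemma \ref{l4.1} and Remark \ref{r3.1}, we have $\omega(B)\ls k(n_B)$ for all $B\in\cb_N$. So (i) follows from Lemma \ref{l2.3}(i).

For (ii), let $B\equiv B(x,C\rho(x))$. Since $\mu(B(x,2\rho(x)))>1$, \eqref{2.1} makes $n_B$ as large as we wish when $C$ is large. Then $\omega(B)/n_B$ is small, and Lemma \ref{l2.3}(iii) applies.

For (iii), we follow an unpublished argument of Lieb; see \cite{rs}. Let $r\equiv\rho(x_j)$ and $B\equiv B(x_j,r)$, so that $\mu(B)\le1$. By minimality, $h_j(x_j)\le m_B(h_j)$. Apply Lemma \ref{l2.3}(ii) to $W+\sum_{l\ne i,j}g(\cdot-x_l)$ and subtract. We obtain
$$g(x_j-x_i)\le m_B(g(\cdot-x_i))+Cr^{2-d}\le g(r)+Cr^{2-d},$$
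and hence $|x_i-x_j|\ge r/C$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{a18} Y. Ameur, Repulsion in low temperature $\beta$-ensembles, Comm. Math. Phys. 359 (2018).

\bibitem{aks} Y. Ameur, N.-G. Kang and S.-M. Seo, The random normal matrix model: insertion of a point charge, Potential Anal. 58 (2023).

\bibitem{ao} Y. Ameur and J. Ortega-Cerd\`a, Beurling--Landau densities of weighted Fekete sets and correlation kernel estimates, J. Funct. Anal. 263 (2012).

\bibitem{ar} Y. Ameur and J. L. Romero, The planar low temperature Coulomb gas: separation and equidistribution, Rev. Mat. Iberoam. 39 (2023).

\bibitem{ase} Y. Ameur and S.-M. Seo, On bulk singularities in the random normal matrix model, Constr. Approx. 47 (2018).

\bibitem{as21} S. Armstrong and S. Serfaty, Local laws and rigidity for Coulomb gases at any temperature, Ann. Probab. 49 (2021).

\bibitem{bbny17} R. Bauerschmidt, P. Bourgade, M. Nikula and H.-T. Yau, Local density for two-dimensional one-component plasma, Comm. Math. Phys. 356 (2017).

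\bibitem{bbny19} R. Bauerschmidt, P. Bourgade, M. Nikula and H.-T. Yau, The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem, Adv. Theor. Math. Phys. 23 (2019).

\bibitem{c98} L. A. Caffarelli, The obstacle problem revisited, J. Fourier Anal. Appl. 4 (1998).

\bibitem{cgz} D. Chafa\"{\i}, N. Gozlan and P.-A. Zitt, First-order global asymptotics for confined particles with singular pair repulsion, Ann. Appl. Probab. 24 (2014).

\bibitem{c91} M. Christ, On the $\overline\partial$ equation in weighted $L^2$ norms in $\mathbb C^1$, J. Geom. Anal. 1 (1991).

\bibitem{dz} A. Dembo and O. Zeitouni, Large Deviations Techniques and Applications, 2nd ed., Springer, 1998.

\bibitem{jlm} B. Jancovici, J. L. Lebowitz and G. Manificat, Large charge fluctuations in classical Coulomb systems, J. Stat. Phys. 72 (1993).

\bibitem{j98} K. Johansson, On fluctuations of eigenvalues of random Hermitian matrices, Duke Math. J. 91 (1998).

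\bibitem{l20} G. Lambert, Maximum of the characteristic polynomial of the Ginibre ensemble, Comm. Math. Phys. 378 (2020).

\bibitem{llz} G. Lambert, T. Lebl\'e and O. Zeitouni, Law of large numbers for the maximum of the two-dimensional Coulomb gas potential, Electron. J. Probab. 29 (2024).

\bibitem{l17} T. Lebl\'e, Local microscopic behavior for 2D Coulomb gases, Probab. Theory Related Fields 169 (2017).

\bibitem{ls18} T. Lebl\'e and S. Serfaty, Fluctuations of two dimensional Coulomb gases, Geom. Funct. Anal. 28 (2018).

\bibitem{mmo} N. Marco, X. Massaneda and J. Ortega-Cerd\`a, Interpolating and sampling sequences for entire functions, Geom. Funct. Anal. 13 (2003).

\bibitem{pr} M. Petrache and S. Rota Nodari, Equidistribution of jellium energy for Coulomb and Riesz interactions, Constr. Approx. 47 (2018).

\bibitem{rs} S. Rota Nodari and S. Serfaty, Renormalized energy equidistribution and local charge balance in 2D Coulomb systems, Int. Math. Res. Not. (2015).

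\bibitem{s15} S. Serfaty, Coulomb Gases and Ginzburg--Landau Vortices, European Mathematical Society, 2015.

\bibitem{s23} S. Serfaty, Gaussian fluctuations and free energy expansion for Coulomb gases at any temperature, Ann. Inst. Henri Poincar\'e Probab. Stat. 59 (2023).

\bibitem{s99} Z. Shen, On fundamental solutions of generalized Schr\"odinger operators, J. Funct. Anal. 167 (1999).

\bibitem{t24} E. Thoma, Overcrowding and separation estimates for the Coulomb gas, Comm. Pure Appl. Math. 77 (2024).

\bibitem{t89} P. Tukia, Hausdorff dimension and quasisymmetric mappings, Math. Scand. 65 (1989).

\end{thebibliography}

\end{document}
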